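\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\HH}{\mathbb{H}^3}
\newcommand{\D}{\mathbb{D}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\hS}{\widehat{S}}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\hull}{hull}

\title{Mayer's determinant formula in hyperbolic three-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
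We extend Mayer's transfer operator formula for the Selberg zeta function to dimension three. To every cofinite Kleinian group $\Gamma$, with or without cusps and torsion, we attach a continued fraction algorithm with finitely many states whose transfer operator $\LL_s$ is of trace class and meromorphic in $s$. Its Fredholm determinant equals the Selberg zeta function of $\Gamma$ times finitely many zeta functions of convex cocompact subgroups. The critical exponents of these subgroups can be taken to be at most $1+\varepsilon$, and at most $1$ for Bianchi groups. The value $1$ is optimal, and no algorithm of this kind codes every closed geodesic exactly once. As an application, for every orientable hyperbolic three-manifold of finite volume and every Bianchi orbifold, $1+t^2>1$ is an eigenvalue of the Laplacian if and only if $1$ is an eigenvalue of $\LL_{1+it}$.
\end{abstract}

\maketitle

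\section{Introduction}\label{intro}

In 1956, Selberg (\cite{Se}) formed a zeta function from the closed geodesics of a hyperbolic surface and found the spectrum of the Laplacian among its zeros. In 1991, Mayer (\cite{Ma}) showed that for the modular surface this function is a Fredholm determinant, built from the transfer operator of the Gauss map. Eigenvalues of Maass forms can therefore be detected by continued fractions. Mayer's formula has since been carried over to large classes of surfaces (see \S\ref{earlier}). For spaces of higher dimension with cusps the problem has, to our knowledge, remained open, even for the Picard group $\PSL_2(\mathbb{Z}[i])$. In this article we solve it for all lattices in $\PSL_2(\C)$.

To be precise, we introduce \emph{Gauss systems}. These are algorithms which, like the Gauss map, have finitely many states and uniformly contracting M\"obius branches that fall into finitely many parabolic families. For every lattice $\Gamma$ and every $\varepsilon>0$ we construct a Gauss system whose transfer operator satisfies
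\begin{equation}\label{main-intro}
\det(1-\LL_s)=Z_\Gamma(s)\prod_{j=1}^J Z_{H_j}(s,\chi_j).
\end{equation}
Here the $H_j$ are convex cocompact subgroups of critical exponent at most $1+\varepsilon$, and the $\chi_j$ are sign characters (Theorem \ref{main}). For Bianchi groups, each $H_j$ is virtually Fuchsian or virtually cyclic. Some overcounting is unavoidable: in any Gauss system which codes all closed geodesics, those coded more than once have exponential growth rate at least $1$, counted with multiplicity (Theorem \ref{sharp}). The extra factors nevertheless leave the spectrum visible. If $\Gamma$ is torsion-free or a Bianchi group, then for real $t\neq0$ the order of $\det(1-\LL_s)$ at $s=1+it$ is exactly the multiplicity of the Laplace eigenvalue $1+t^2$ (Corollaries \ref{manifolds} and \ref{bianchi}).

The main obstacle is that a Markov coding miscounts the closed geodesics on the boundary of its partition, and in dimension three these are numerous and hard to identify. We therefore choose the boundary first. We cut the Riemann sphere along limit sets of closed surface subgroups, lift the geodesic flow to pairs of points of the cut sphere, and induce on a cross-section that stays away from the cusps. The induced map is Markov, and a closed geodesic is miscounted only if its endpoints lie on a cut.

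Several ingredients are borrowed. The surface subgroups are those of Kahn and Markovic (\cite{KM}) and of Kahn and Wright (\cite{KW}). We select finitely many of them as Bergeron and Wise do (\cite{BW}), and describing a point by a choice of side for every wall goes back to Sageev (\cite{Sa}). That a hyperbolic flow with totally disconnected transversals has an exact Markov coding is an idea of Bowen (\cite{Bo}), and disconnecting the past and the future separately resembles Putnam's $s/u$-bijective pairs (\cite{Pu}). The meromorphic continuation of $\LL_s$ follows Mayer's method.

We begin in \S\ref{notation} with notation for Kleinian groups and their zeta functions, and in \S\ref{earlier} we review earlier determinant formulae. Gauss systems and their transfer operators are the subject of \S\ref{gauss}, and the cut sphere is described in \S\ref{walls}. We construct our system in \S\ref{section}--\S\ref{cusps}, prove \eqref{main-intro} in \S\ref{formula} and show in \S\ref{optimal} that it is optimal. Section \ref{examples} applies the formula to the spectra of three-manifolds and of Bianchi groups.

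\section{Kleinian groups and their zeta functions}\label{notation}

\subsection{Frames and cusps}

The group $G:=\PSL_2(\C)$ acts on the upper half-space $\HH$ and on its boundary $S:=\C\cup\{\infty\}$. Diameters in $S$ refer to the chordal metric
\[\rho(z,w):=\frac{2|z-w|}{\sqrt{(1+|z|^2)(1+|w|^2)}}.\]
We write $\D$ for the open unit disc and $\D_r$ for the closed disc $\{|z|\le r\}$. Let $v_0$ be the unit tangent vector at $o:=(0,1)\in\HH$ pointing towards $0$. A \emph{frame} for a unit tangent vector $v$ is an element $g\in G$ with $gv_0=v$. It is unique up to composition on the right with a rotation $z\mapsto e^{i\alpha}z$. If $g$ is a frame for $v$, then $z\mapsto g(e^{-t}z)$ is a frame for the image of $v$ under the geodesic flow at time $t$.

Throughout, $\Gamma\subset G$ is a discrete subgroup of finite covolume. We use the following standard facts (see \cite{EGM}). For a cusp $\zeta\in S$, the parabolic elements fixing $\zeta$ form, with the identity, a group $P_\zeta\cong\mathbb{Z}^2$ of finite index in the stabiliser of $\zeta$. There are finitely many orbits of cusps, possibly none. There is a locally finite, $\Gamma$-invariant family of disjoint open horoballs $O_\zeta$ whose complement, the \emph{thick part}, is compact modulo $\Gamma$. Every complete geodesic meets the thick part. Finally, if $K\subset\HH$ is compact, then $\Gamma K$ misses some horoball at each cusp.

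\begin{lem}\label{excursion}
Let $\zeta$ be a cusp and let $K\subset\HH$ be compact. There is an $R>0$ such that for all $p,p'\in P_\zeta K$, every point of $[p,p']\cap\Gamma K$ lies within distance $R$ of $p$ or $p'$.
\end{lem}
\begin{proof}
Assume that $\zeta=\infty$. The Euclidean height is at least some $h_0>0$ on $P_\zeta K$ and at most some $h_1$ on $\Gamma K$. Along a geodesic it has the form $c/\cosh t$ or $ce^{\pm t}$. Hence if $q\in[p,p']\cap\Gamma K$, the height increases monotonically from one of $p,p'$ to $q$. Over a distance $\tau$ it then grows by a factor of at least $e^\tau/2$, so we may take $R=\log(2h_1/h_0)$.
\end{proof}

\subsection{Selberg zeta functions}

We count hyperbolic elements as loxodromic. For a loxodromic $\gamma\in\Gamma$, let $\gamma^+$ and $\gamma^-$ be its attracting and repelling fixed points, $\kappa(\gamma)$ its multiplier at $\gamma^+$, and $\ell(\gamma):=-\log|\kappa(\gamma)|$ its translation length. Let $H\subset\Gamma$ be a subgroup containing $\gamma$. The centraliser $\mathcal{C}_H(\gamma)$ consists of the elements of $H$ fixing both $\gamma^+$ and $\gamma^-$, and it acts on the axis of $\gamma$ by translations. If $\ell_0$ is the least positive translation length of this action and $m_0$ is the order of its kernel, we set
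\[\nu_H(\gamma):=\frac{\ell_0}{m_0\,\ell(\gamma)}\qquad\text{and}\qquad w_s(\gamma):=\frac{e^{-s\ell(\gamma)}}{|1-\kappa(\gamma)|^2}.\]
The \emph{Selberg zeta function} of $H$ and a character $\chi:H\to\{\pm1\}$ is
\begin{equation}\label{Z}
Z_H(s,\chi):=\exp\Big(-\sum_{[\gamma]_H}\nu_H(\gamma)\chi(\gamma)w_s(\gamma)\Big),
\end{equation}
where the sum runs over the loxodromic conjugacy classes of $H$. We omit $\chi$ when it is trivial.\footnote{Our $Z_\Gamma(s)$ is the function $Z(s-1)$ of \cite{EGM,Fm}, so the critical line is $\re s=1$.} For torsion-free $H$, this is the familiar product of the factors $1-\chi(\gamma)\kappa(\gamma)^k\overline{\kappa(\gamma)}{}^{\,l}e^{-s\ell(\gamma)}$ over primitive classes and $k,l\ge0$. The series in \eqref{Z} converges absolutely for $\re s>2$ when $H=\Gamma$. When $H$ is convex cocompact, it does so for $\re s$ greater than the critical exponent $\delta(H)$.

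\begin{lem}\label{orbits}
Let $H\subset\Gamma$ act on a set $\mathcal{T}$, with stabilisers $H_t$. Let $W$ be an $H$-invariant function on the set of pairs $(\gamma,t)$ with $\gamma\in H$ loxodromic and $\gamma t=t$. Then
\[\sum_{[\gamma]_H}\nu_H(\gamma)\sum_{\gamma t=t}W(\gamma,t)=\sum_{[\gamma,t]}\nu_{H_t}(\gamma)W(\gamma,t)=\sum_{t\in H\backslash\mathcal{T}}\ \sum_{[\gamma]_{H_t}}\nu_{H_t}(\gamma)W(\gamma,t),\]
provided that $W\ge0$ or that the sums are finite for $|W|$. The middle sum runs over $H$-orbits of pairs.
\end{lem}
\begin{proof}
The orbit of $t$ under $\mathcal{C}_H(\gamma)$ has $[\mathcal{C}_H(\gamma):\mathcal{C}_{H_t}(\gamma)]=\nu_{H_t}(\gamma)/\nu_H(\gamma)$ elements, which gives the first equality. The second is a regrouping of terms.
\end{proof}

The following two known results are needed only in \S\ref{examples}.

\begin{thm}\label{known}
\leavevmode
\begin{enumerate}
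\item[(i)] {\rm(The trace formula; \cite{EGM,Fm}.)} The function $Z_\Gamma$ continues holomorphically to a neighbourhood of $\{\re s\ge1\}\setminus\mathbb{R}$. For real $t\ne0$, its order at $1+it$ is the multiplicity of $1+t^2$ as an eigenvalue of the Laplacian on $L^2(\Gamma\backslash\HH)$.\footnote{We use only this part of the divisor computed in \cite{Fm}. That paper also reports branch points for $\PSL_2$ over the Eisenstein integers, which would be hard to reconcile with \eqref{main-intro}. They appear to be spurious: up to a common sign, the parabolic and cuspidal elliptic terms of the trace formula contribute residues $\frac13$ and $\frac23\cos\frac{2\pi n}3$ to $Z_\Gamma'/Z_\Gamma$ at $s=1-n$, $n\ge1$, and these add up to an integer.}
\item[(ii)] {\rm(Patterson--Perry, Bunke--Olbrich; \cite{PP,BO}.)} If $H\subset G$ is torsion-free and convex cocompact, then $Z_H$ is meromorphic on $\C$, and all of its zeros and poles in $\re s\ge1$ are real.
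\end{enumerate}
\end{thm}

\section{Some determinant formulae}\label{earlier}

This section recalls Mayer's theorem, on which the definitions of \S\ref{gauss} are modelled, and the extensions of it that are closest to ours.

\subsection{The Gauss map}\label{mayer}

The inverse branches of the Gauss map are $z\mapsto1/(z+n)$, $n\ge1$, and its transfer operator is
\[\mathcal{M}_sf(z):=\sum_{n\ge1}(z+n)^{-2s}f\Big(\frac1{z+n}\Big).\]
Mayer (\cite{Ma}) proved that $\mathcal{M}_s$ is nuclear on a space of holomorphic functions, that it continues meromorphically in $s$, and that $\det(1-\mathcal{M}_s^2)$ is the Selberg zeta function of the modular surface. The last statement rests on a bijection between hyperbolic conjugacy classes of $\PSL_2(\mathbb{Z})$ and cycles of the second iterate of the Gauss map. In 2001, Lewis and Zagier (\cite{LZ}) related the eigenfunctions of $\mathcal{M}_s$ to Maass forms.

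\subsection{Other surfaces}

In 1991, Pollicott (\cite{Po}) treated compact surfaces, and in 1997 Morita (\cite{Mo}) treated cofinite Fuchsian groups. For surfaces, only finitely many primitive closed geodesics need be miscounted. They produce elementary correction factors, as in the formula of Mayer, M\"uhlenbruch and Str\"omberg for Hecke triangle groups (\cite{MMS}). Codings that need no correction were found for these groups by M\"oller and Pohl (\cite{MP}). Such codings were axiomatised as \emph{strict transfer operator approaches} by Fedosova and Pohl (\cite{FP}), and Pohl and Wabnitz (\cite{PW}) constructed them for a large class of non-compact orbisurfaces.

\subsection{Higher dimensions}\label{higher}

For compact hyperbolic manifolds, Ruelle (\cite{Ru}) in 1976 and Fried (\cite{Fr}) in 1986 wrote dynamical zeta functions as alternating products of Fredholm determinants; see \cite{PP} for the convex cocompact case. The auxiliary determinants record the overlaps of a Markov partition, and the method does not locate their zeros. It therefore does not say which eigenvalues of the main operator have spectral meaning. A single determinant is available for Schottky groups (\cite{GLZ}), which have infinite covolume.

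Less is known in the presence of cusps. In 2008, Hilgert and Pohl (\cite[\S4]{HP}) expressed the expectation that their coding of surfaces would extend to certain groups in higher dimensions. For the Picard group there are the complex continued fractions of A.~L.~Schmidt (\cite{Sc}) and their reflective version (\cite{CFHS}). Li and Pan (\cite{LP}) coded a set of geodesics of full measure in geometrically finite manifolds, which suffices for exponential mixing. In 2026, Bruggeman, Choie, Miatello and Pohl (\cite{BCMP}) took the cohomological side of the Lewis--Zagier theory to spaces of rank one. We know of no analogue of Mayer's formula for any of these systems in dimension three.

\section{Gauss systems and their transfer operators}\label{gauss}

Here we describe a class of algorithms for which the analytic part of Mayer's argument goes through. We then express the Fredholm determinant in terms of how often each closed geodesic is coded.

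\subsection{Gauss systems}

It is convenient to work in $\HH$ rather than in the quotient, so the `states' of an algorithm are the orbits of vertices of the graph below.

\begin{defn}\label{gs}
A \emph{Gauss system} for $\Gamma$ is a directed graph without multiple edges, on which $\Gamma$ acts with finitely many orbits of vertices, together with an equivariant assignment of a unit tangent vector $v_b$ to each vertex $b$. Choosing frames $g_b$ for the $v_b$, we require the following.
\begin{enumerate}
\item[(a)] There is a $\theta\in(0,1)$ such that $g_b^{-1}g_{b'}(\D)\subset\D_\theta$ for every edge $b\to b'$.
\item[(b)] Apart from finitely many orbits of edges, all edges belong to the $\Gamma$-translates of finitely many \emph{cusp families}. A cusp family is a set of edges $b\to ub'$, where $\zeta$ is a cusp with $|g_{b'}^{-1}\zeta|>1$ and $u$ runs through all but finitely many elements of $P_\zeta$.
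\end{enumerate}
\end{defn}

These conditions do not depend on the frames, and neither do the discs $D_b:=g_b\D$ and the base points $p_b:=g_bo$. Vertex stabilisers are finite, and only finitely many vertices have their base point in a given bounded set.

By (a) and the Schwarz--Pick lemma, if a path with $n$ edges leads from $b$ to $b'$, then $g_b^{-1}g_{b'}$ contracts the Poincar\'e metric of $\D$ by the factor $\theta^n$. In particular, the vertices of a path are distinct. If $n\ge1$ and $b'=\gamma b$, then $\gamma$ is loxodromic, with
\begin{equation}\label{loops}
\gamma^+\in g_b\D_\theta,\qquad\gamma^-\notin D_b\qquad\text{and}\qquad|\kappa(\gamma)|\le\theta^n.
\end{equation}

\begin{defn}
A \emph{periodic path} of $\gamma$ is a bi-infinite path $(c_k)_{k\in\mathbb{Z}}$, taken up to a shift of indices, such that for some $n\ge1$ we have $\gamma c_k=c_{k+n}$ for all $k$. The \emph{multiplicity} $M(\gamma)$ is the number of periodic paths of $\gamma$. The system is \emph{complete} if every loxodromic element has a positive power of non-zero multiplicity.
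\end{defn}

The bijection of \S\ref{mayer} corresponds to the case $M\equiv1$.

\subsection{The transfer operator}

Let $\mathcal{H}$ be the Hardy space of the bidisc $\D^2$, with orthonormal basis $z^kw^l$, $k,l\ge0$. For a holomorphic function $\varphi$, put $\varphi^*(w):=\overline{\varphi(\bar w)}$, and similarly in several variables. If $\varphi\in G$ maps $\D$ into $\D_\theta$, define
\[\tau_s(\varphi)f(z,w):=\exp\Big(\frac s2\big(\log\varphi'(z)+(\log\varphi')^*(w)\big)\Big)\,f(\varphi(z),\varphi^*(w)),\qquad f\in\mathcal{H}.\]
The weight does not depend on the branch of $\log\varphi'$, and for $w=\bar z$ it equals $|\varphi'(z)|^s$. We have $\tau_s(\varphi\psi)=\tau_s(\psi)\tau_s(\varphi)$. The image of $z^kw^l$ has norm at most $\theta^{k+l}$ times the supremum of the weight, so $\tau_s(\varphi)$ is of trace class. If $\kappa$ is the multiplier of $\varphi$ at its fixed point in $\D$, then the holomorphic fixed point formula (\cite{Ru}; see also \cite{GLZ}) gives
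\begin{equation}\label{trace}
\tr\tau_s(\varphi)=\frac{|\kappa|^s}{|1-\kappa|^2}.
\end{equation}

Given a Gauss system, choose representatives $b_1,\dots,b_N$ of the orbits of vertices, with frames $g_i$ and stabilisers $\Gamma_i$. Put $E_{ij}:=\{\gamma\in\Gamma\ |\ b_i\to\gamma b_j\}$. The \emph{transfer operator} acts on $\mathcal{H}^N$ by
\begin{equation}\label{L}
(\LL_sf)_j:=\sum_{i=1}^N\frac1{|\Gamma_i|}\sum_{\gamma\in E_{ij}}\tau_s(g_i^{-1}\gamma g_j)f_i.
\end{equation}

\begin{prop}\label{continuation}
The series \eqref{L} converges absolutely in trace norm for $\re s>1$. It continues to a meromorphic family of trace class operators on $\C$ whose poles are simple, have residues of finite rank and lie in $\{1,0,-1,\dots\}$. In particular, $\det(1-\LL_s)$ is meromorphic on $\C$ and holomorphic off these points.
\end{prop}
\begin{proof}
Two distinct cosets of the form $P_\zeta\gamma_0$ share at most one element. By (b), the set $E_{ij}$ is therefore the disjoint union of a finite set and finitely many cofinite subsets of cosets $P_\zeta\gamma_0$ with $|(\gamma_0g_j)^{-1}\zeta|>1$. It suffices to treat one such subset, and we may discard finitely many of its elements.

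Choose $h\in G$ with $h\zeta=\infty$, so that $hP_\zeta h^{-1}$ consists of the translations by a lattice $\Lambda\subset\C$. Put $\alpha(z):=g_i^{-1}h^{-1}(1/z)$ and $\beta:=h\gamma_0g_j$. The maps $g_i^{-1}\gamma g_j$ in question are
\[\varphi_\lambda(z)=\psi(1/\lambda,z),\qquad\text{where}\quad\lambda\in\Lambda\quad\text{and}\quad\psi(q,z):=\alpha\Big(\frac{q}{1+q\beta(z)}\Big).\]
The pole of $\beta$ lies outside $\D_1$, and letting $\lambda\to\infty$ in (a) shows that $\alpha(0)\in\D_\theta$. Hence there is a $q_0>0$ such that, near $\D_{q_0}\times\D_1$, the function $\psi$ is holomorphic with $|\psi|\le(1+\theta)/2$, and $\partial_z\psi=q^2e^{\omega(q,z)}$ with $\omega$ holomorphic. For $|\lambda|>1/q_0$ we get $\tau_s(\varphi_\lambda)=|\lambda|^{-2s}T_s(1/\lambda,1/\bar\lambda)$, where
\[T_s(q,q')f(z,w):=e^{\frac s2(\omega(q,z)+\omega^*(q',w))}f(\psi(q,z),\psi^*(q',w)).\]
This is a holomorphic function of $(s,q,q')$ with values in the trace class. Expand it as $\sum_{k,l}T_{k,l}(s)q^kq'^l$. By Cauchy's estimates, $T_{k,l}(s)$ has trace norm $O(q_0^{-k-l})$, locally uniformly in $s$. It has finite rank because $\psi(0,z)$ is constant. For $\re s>1$,
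\[\sum_{|\lambda|>2/q_0}\tau_s(\varphi_\lambda)=\sum_{k,l\ge0}T_{k,l}(s)\sum_{|\lambda|>2/q_0}|\lambda|^{-2s}\lambda^{-k}\bar\lambda^{-l},\]
with absolute convergence. For each $n$, the terms with $k+l\ge n$ converge locally uniformly in trace norm on $\re s>1-n/2$. Up to finitely many terms, each inner sum is a Kronecker--Eisenstein series. Such a series is entire if $k\ne l$, and its only singularity is a simple pole at $s=1-k$ if $k=l$ (\cite[Ch.~VIII]{We}). This proves the claims about $\LL_s$. The determinant is meromorphic since the residues have finite rank.
\end{proof}

\subsection{Periodic paths and the determinant}

Let $\Pi_i^n$ be the set of pairs consisting of an element $\gamma\in\Gamma$ and a path with $n$ edges from $b_i$ to $\gamma b_i$.

\begin{lem}\label{count}
For every class function $W\ge0$ on the loxodromic elements of $\Gamma$,
\[\sum_{n\ge1}\frac1n\sum_{i=1}^N\frac1{|\Gamma_i|}\sum_{\Pi_i^n}W(\gamma)=\sum_{[\gamma]_\Gamma}\nu_\Gamma(\gamma)M(\gamma)W(\gamma).\]
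\end{lem}
\begin{proof}
A path from $b_i$ to $\gamma b_i$ extends uniquely to a periodic path of $\gamma$. The left-hand side is thus a sum over $\Gamma$-orbits of triples $(\gamma,\mathbf{c},c)$, where $\mathbf{c}$ is a periodic path of $\gamma$ and $c$ is a vertex of $\mathbf{c}$. A triple contributes $W(\gamma)/n$ divided by the order of its stabiliser.

Fix $(\gamma,\mathbf{c})$, let $H$ be the stabiliser of $\mathbf{c}$, and let $\ell_0,m_0$ be as in the definition of $\nu_H(\gamma)$. The group $\mathcal{C}_H(\gamma)$ acts by translations both on $\mathbf{c}$ and on the axis of $\gamma$. In both cases the kernel is its torsion subgroup, and the quotient is infinite cyclic, so the two translation numbers are proportional. Hence the vertices of $\mathbf{c}$ fall into $n\ell_0/\ell(\gamma)$ orbits, each with stabiliser of order $m_0$. Together they contribute $\nu_H(\gamma)W(\gamma)$, and Lemma \ref{orbits} finishes the proof.
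\end{proof}

\begin{prop}\label{det}
If $\re s>1$ and the series below converges absolutely, then
\[\det(1-\LL_s)=\exp\Big(-\sum_{[\gamma]_\Gamma}\nu_\Gamma(\gamma)M(\gamma)w_s(\gamma)\Big).\]
\end{prop}
\begin{proof}
By \eqref{trace} and \eqref{L}, $\tr\LL_s^n$ is the sum of $w_s(\gamma_1\cdots\gamma_n)/(|\Gamma_{i_0}|\cdots|\Gamma_{i_{n-1}}|)$ over all indices $i_0,\dots,i_n$ with $i_n=i_0$ and all $\gamma_k\in E_{i_{k-1}i_k}$. These data determine $\gamma=\gamma_1\cdots\gamma_n$ and the path $c_k=\gamma_1\cdots\gamma_kb_{i_k}$. Conversely, given $\gamma$ and the path, there are $|\Gamma_{i_k}|$ choices of $\gamma_1\cdots\gamma_k$ for each $0<k<n$. Therefore
\[\tr\LL_s^n=\sum_{i=1}^N\frac1{|\Gamma_i|}\sum_{\Pi_i^n}w_s(\gamma).\]
By Lemma \ref{count} and linearity, $\sum_n\frac1n\tr\LL_s^n$ converges absolutely to the series in the statement. The identity $\det(1-t\LL_s)=\exp(-\sum_n\frac{t^n}n\tr\LL_s^n)$, valid for small $t$, thus extends to $t=1$.
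\end{proof}

\section{Walls and the cut sphere}\label{walls}

We now choose the curves along which the sphere is to be cut, and we count the points lying over a loxodromic fixed point.

\subsection{Wall systems}

By a \emph{surface group} we mean a subgroup of $G$ that is quasiconformally conjugate to a torsion-free cocompact Fuchsian group. Its limit set is a Jordan curve $C$, and it acts cocompactly on the convex hull $\hull(C)\subset\HH$.

\begin{defn}
A \emph{wall system} $\W$ is a finite union of $\Gamma$-orbits of limit sets of surface subgroups of $\Gamma$, called \emph{walls}, such that any two distinct points of $S$ lie in different components of the complement of some wall.
\end{defn}

\begin{thm}[Kahn--Markovic, 2012 \cite{KM}; Kahn--Wright, 2021 \cite{KW}]\label{surfaces}
Let $\varepsilon>0$. Any two open round discs in $S$ with disjoint closures are separated by the limit set of a surface subgroup of $\Gamma$ that is $(1+\varepsilon)$-quasiconformally conjugate to a Fuchsian group.
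\end{thm}

This is Theorem 1.1 of \cite{KW} together with its cocompact analogue, applied to a torsion-free subgroup of finite index. Without control of the quasiconformal constant it was also proved by Cooper and Futer (\cite{CF}).

\begin{cor}\label{exist}
For every $\varepsilon>0$ there is a wall system whose surface groups have critical exponent at most $1+\varepsilon$.
\end{cor}
\begin{proof}
The endpoints of any unit tangent vector are separated by a curve as in Theorem \ref{surfaces}, and so are the endpoints of all nearby vectors. By compactness, finitely many orbits of curves suffice for all vectors based in the thick part, and hence for all geodesics. A $(1+\varepsilon)$-quasiconformal map is H\"older continuous with exponent $1/(1+\varepsilon)$, so the curves have Hausdorff dimension at most $1+\varepsilon$. This dimension equals the critical exponent (\cite{Su}).
\end{proof}

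Fix a wall system $\W$. The stabiliser $\Gamma_C$ of a wall acts properly on $\hull(C)$, so it contains the corresponding surface group with finite index. Since these actions are cocompact and there are finitely many orbits of walls, we have the following.
\begin{enumerate}
\item[(W1)] All hulls lie in $\Gamma K_0$ for some compact $K_0\subset\HH$. In particular, no wall contains a cusp.
\item[(W2)] A compact subset of $\HH$ meets only finitely many hulls. In particular, only finitely many walls have diameter greater than a given positive number.
\end{enumerate}

\begin{lem}\label{axis}
Let $\gamma\in\Gamma$ be loxodromic. A wall contains $\gamma^+$ if and only if it contains $\gamma^-$, and this happens if and only if it is preserved by a positive power of $\gamma$. The number of such walls is bounded independently of $\gamma$.
\end{lem}
\begin{proof}
A wall preserved by a positive power of $\gamma$ is closed and infinite, so it contains both fixed points. Conversely, let $C$ contain $\gamma^+$ and another point $z$. Then $\gamma^{-n}C$ contains $\gamma^+$ and $\gamma^{-n}z$, and the latter tends to $\gamma^-$. By (W2), the walls $\gamma^{-n}C$, $n\ge0$, are finite in number, so a power of $\gamma$ preserves $C$. The same argument applies to $\gamma^-$. Finally, the hulls of all these walls contain the axis of $\gamma$. If there are any, then by (W1) we may conjugate $\gamma$ so that its axis meets $K_0$, and (W2) gives the bound.
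\end{proof}

\subsection{The cut sphere}\label{cut}

The \emph{sides} of a wall $C$ are the closures of the two components of $S\setminus C$. The \emph{cut sphere} is
\[\hS:=\{x=(\xi,(x_C)_{C\in\W})\ |\ \xi\in S,\ x_C\text{ is a side of }C\text{ and }\xi\in x_C\text{ for all }C\}.\]
It is a closed subset of the product of $S$ with countably many two-point spaces, hence compact. The group $\Gamma$ acts on it, and $\pi(x):=\xi$ defines a continuous equivariant surjection $\pi:\hS\to S$. Since walls separate points, $x$ is determined by its sides. Thus $\hS$ embeds in a Cantor set, and every clopen subset of $\hS$ or $\hS\times\hS$ is determined by the sides of finitely many walls.

A point of $\pi^{-1}(\xi)$ amounts to a free choice of side for each wall through $\xi$. By (W1), a cusp $\zeta$ has only one preimage. If $X\subset\hS$ is open and $\zeta\in\pi X$, then the compact set $\pi(\hS\setminus X)$ misses $\zeta$. Hence
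\begin{equation}\label{cuspnbhd}
X\text{ contains the full preimage of a neighbourhood of }\zeta.
\end{equation}

Label the two sides of each wall $+$ and $-$, and let $e(\gamma,C)=\pm1$ be the label of the image under $\gamma$ of the positive side of $C$. Then $e(\gamma\gamma',C)=e(\gamma,\gamma'C)e(\gamma',C)$. For a finite, possibly empty set $A\subset\W$, it follows that
\[\chi_A(\gamma):=\prod_{C\in A}e(\gamma,C)\]
is a character of the setwise stabiliser $\Gamma_A$.

\begin{lem}\label{fibre}
A loxodromic $\gamma\in\Gamma$ has the same number $m(\gamma)$ of fixed points in $\pi^{-1}(\gamma^+)$ as in $\pi^{-1}(\gamma^-)$. This number is bounded independently of $\gamma$, and
\[m(\gamma)=\sum_{A\text{ finite},\ \gamma A=A}\chi_A(\gamma).\]
\end{lem}
\begin{proof}
By Lemma \ref{axis}, both fibres consist of the choices of sides for the same set of walls, whose size is bounded. Split this set into cycles under $\gamma$. A cycle $A$ admits $1+\chi_A(\gamma)$ invariant choices of sides. Multiply these numbers and expand, noting that by Lemma \ref{axis} the finite $\gamma$-invariant sets of walls are exactly the unions of these cycles.
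\end{proof}

\section{Mayer's determinant formula in hyperbolic three-space}\label{construction}

In \S\ref{section}--\S\ref{cusps} we build from $\W$ a Gauss system with $M(\gamma)=m(\gamma)^2$. The determinant formula follows in \S\ref{formula}, and \S\ref{optimal} shows that the overcounting cannot be substantially reduced.

\subsection{A cross-section}\label{section}

Let $\Omega:=\{(y,x)\in\hS\times\hS\ |\ \pi y\ne\pi x\}$. Let $\G$ be the space of triples $(y,x,v)$, where $(y,x)\in\Omega$ and $v$ is a unit vector along the geodesic from $\pi y$ to $\pi x$. The group $\Gamma$ acts properly discontinuously on $\G$, and the geodesic flow lifts to a flow $\Phi_t$ whose flow lines are the fibres of $\G\to\Omega$. By a \emph{section} we mean a closed, $\Gamma$-invariant subset of $\G$ which is compact modulo $\Gamma$ and whose projection to $\Omega$ is a local homeomorphism. A section $\Sigma$ has a basis of compact open sets, and $\Sigma^\circ:=\bigcup_{|t|<1}\Phi_t\Sigma$ is open in $\G$.

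\begin{lem}\label{sect}
There are a section $\Sigma$ and a $t_0>0$ such that
\begin{enumerate}
\item[(i)] every point of $\G$ based in the thick part reaches $\Sigma$ at some time $t$ with $|t|<2$, and
\item[(ii)] distinct points of $\Sigma$ on one flow line are at least time $t_0$ apart.
\end{enumerate}
\end{lem}
\begin{proof}
Let $w\in\G$ have base point $p$ and stabiliser $\Gamma_w$. Consider the triples which are based at the point of their geodesic nearest to $p$. They form a closed, $\Gamma_w$-invariant set that projects homeomorphically onto $\Omega$. In this set, choose a compact open, $\Gamma_w$-invariant neighbourhood $V$ of $w$ so small that $\gamma V\cap V=\varnothing$ for $\gamma\notin\Gamma_w$. Then $\Gamma V$ is a section through $w$. By compactness, there are sections $\Sigma_1,\dots,\Sigma_n$ such that the sets $\Sigma_i^\circ$ cover all points based in the thick part.

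Two sections $\Sigma',\Sigma''$ can be merged as follows. Their intersection is compact modulo $\Gamma$ and lies in the open subset $\Sigma''\cap(\Sigma')^\circ$ of $\Sigma''$. Hence it is contained in $\Gamma V$ for some compact open $V\subset\Sigma''\cap(\Sigma')^\circ$. Since $\Gamma V$ is clopen in $\Sigma''$, the disjoint union of $\Sigma'$ and $\Sigma''\setminus\Gamma V$ is a section. It contains $\Sigma'$, and every point of $\Sigma''$ reaches it at a time $t$ with $|t|<1$. Merging $\Sigma_2,\dots,\Sigma_n$ into $\Sigma_1$ in turn gives a section $\Sigma$ satisfying (i). Property (ii) follows from cocompactness and the local injectivity of $\Sigma\to\Omega$.
\end{proof}

Fix $\theta$ with $1/\cosh t_0<\theta<1$. For $0<|\kappa|\le e^{-t_0}$, the map $z\mapsto\kappa z$ multiplies chordal distances in $\D_1$ by at most $2|\kappa|/(1+|\kappa|^2)\le1/\cosh t_0$. Also $e^{-t_0}<\theta$. Hence there is a neighbourhood $\U$ of the identity in $G$ such that for all $h,h'\in\U$ and all such $\kappa$, we have $|h(0)|\le1/4$, and the map $\varphi(z):=h(\kappa h'(z))$ satisfies
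\begin{equation}\label{contract}
\varphi(\D)\subset\D_\theta\qquad\text{and}\qquad\rho(\varphi z,\varphi w)\le\theta\rho(z,w)\quad\text{for }z,w\in\D_{1/2}.
\end{equation}
We take $\U$ to be symmetric, and invariant under conjugation by the rotations about $0$ and by $\iota(z):=1/z$.

Next we divide $\Sigma$ into small pieces. Each $w\in\Sigma$ has a compact open, $\Gamma_w$-invariant neighbourhood in $\Sigma$ which is disjoint from its translates by $\Gamma\setminus\Gamma_w$, projects injectively to $\Omega$, and has all its vectors in $g\,\U v_0$, where $g$ is a frame for the vector of $w$. Finitely many of these, say $V_1,\dots,V_n$ about $w_1,\dots,w_n$, cover $\Sigma$ modulo $\Gamma$. The non-empty sets
\[a=\gamma\big(V_j\setminus\Gamma(V_1\cup\dots\cup V_{j-1})\big),\qquad\gamma\in\Gamma/\Gamma_{w_j},\]
partition $\Sigma$ into compact open \emph{pieces}. To such a piece we assign the vector $v_a$ of $\gamma w_j$ and a frame $g_a$ for it. Its projection $U_a$ is clopen in $\hS\times\hS$, and
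\begin{equation}\label{ends}
|g_a^{-1}\pi x|\le1/4\qquad\text{and}\qquad|g_a^{-1}\pi y|\ge4\qquad\text{for all }(y,x)\in U_a.
\end{equation}

Suppose that a flow line meets $a$ and, a time $t>0$ later, meets $a'$. Then $t\ge t_0$, and $g_a^{-1}g_{a'}$ has the form $z\mapsto h(\kappa h'(z))$ with $h,h'\in\U$ and $|\kappa|=e^{-t}$. It therefore satisfies \eqref{contract}. In particular $g_{a'}\D\subsetneq g_a\D$, so \emph{the order in which two pieces are met is the same on every flow line that meets both}. The map $(g_{a'}\iota)^{-1}(g_a\iota)$ has the same form, and $\iota$ is a chordal isometry. Arguments about the future thus apply to the past once each $g_a$ is replaced by $g_a\iota$.

\subsection{Boxes and the Markov property}\label{boxes}

For $\delta_0>0$ and a piece $a$, let $\W_a$ be the finite set of walls $C$ with $\diam g_a^{-1}C\ge\delta_0$. An \emph{$a$-cell} is an equivalence class of points of $\hS$ having the same side at every wall of $\W_a$. The $a$-cells form a finite clopen partition of $\hS$, which depends equivariantly on $a$. As there are finitely many orbits of pieces, we may fix $\delta_0$ so small that each $U_a$ is a union of products of two $a$-cells. We also require that every spherical cap of chordal radius $\delta_0$ which meets $\D_{1/4}$ lies in $\D_{1/2}$.

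\begin{defn}
A \emph{box} is a triple $b=(a,Y_b,X_b)$, where $a$ is a piece and $Y_b,X_b$ are $a$-cells with $Y_b\times X_b\subset U_a$. We put $v_b:=v_a$ and $g_b:=g_a$, and we say that $b$ \emph{contains} the points of $Y_b\times X_b$. A point of $\Omega$ is contained in one box for each visit of its flow line to $\Sigma$. These boxes, in order of time, form its \emph{itinerary}. We write $b\to b'$ if $b'$ immediately follows $b$ in some itinerary.
\end{defn}

The boxes form a directed graph with finitely many orbits of vertices, and condition (a) of Definition \ref{gs} holds by \eqref{contract}.

\begin{lem}\label{nest}
Suppose that $b'$ comes after $b$ in some itinerary, not necessarily immediately. Then $X_{b'}\subset X_b$ and $Y_b\subset Y_{b'}$. Moreover, if two points of $X_{b'}$ have different sides at a wall $C$, then
\begin{equation}\label{shrink}
\diam g_b^{-1}C\le\theta\diam g_{b'}^{-1}C<\delta_0.
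\end{equation}
\end{lem}
\begin{proof}
Let $x,x'\in X_{b'}$ have different sides at $C$. Then $\diam g_{b'}^{-1}C<\delta_0$, so one side of $g_{b'}^{-1}C$ lies in a cap of radius $\delta_0$. That side contains $g_{b'}^{-1}\pi x$ or $g_{b'}^{-1}\pi x'$. By \eqref{ends} and the choice of $\delta_0$, we get $g_{b'}^{-1}C\subset\D_{1/2}$, and \eqref{contract} gives \eqref{shrink}. It follows that $X_{b'}$ lies in a single cell of the piece of $b$. Since it meets $X_b$, it lies in $X_b$. The claim about $Y_b$ is symmetric.
\end{proof}

\begin{lem}\label{markov}
If $b\to b'$, then $b'$ immediately follows $b$ in the itinerary of every point of $Y_b\times X_{b'}$.
\end{lem}
\begin{proof}
By Lemma \ref{nest}, $Y_b\times X_{b'}$ is the set of points contained in both $b$ and $b'$, and $b$ comes first for all of them. Suppose that a box $c$ lies in between for one such point. Then $Y_b\subset Y_c$ and $X_{b'}\subset X_c$, so $c$ contains all of $Y_b\times X_{b'}$. Since the order of pieces does not depend on the flow line, $c$ lies between $b$ and $b'$ in every itinerary containing both. This contradicts $b\to b'$.
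\end{proof}

\begin{prop}\label{coding}
Every bi-infinite path of boxes is the itinerary of exactly one point of $\Omega$. Every loxodromic $\gamma\in\Gamma$ has exactly $m(\gamma)^2$ periodic paths.
\end{prop}
\begin{proof}
Let $(c_k)$ be a bi-infinite path. The compact sets $X_{c_k}$ decrease with $k$ and the $Y_{c_k}$ increase, so there are points $x\in\bigcap X_{c_k}$ and $y\in\bigcap Y_{c_k}$. By Lemmas \ref{markov} and \ref{sect}(ii), the itinerary of $(y,x)$ is $(c_k)$. If two points of $\bigcap X_{c_k}$ had different sides at a wall $C$, then \eqref{shrink} would give $\diam g_{c_0}^{-1}C\le\theta^k\delta_0$ for all $k\ge0$, which is absurd. So $x$ is unique, and likewise $y$.

If the path is a periodic path of $\gamma$, then $\gamma$ fixes $(y,x)$ by uniqueness. By \eqref{loops} and \eqref{ends}, we have $\pi x=\gamma^+$ and $\pi y=\gamma^-$. Conversely, let $(y,x)$ be a fixed point over $(\gamma^-,\gamma^+)$. Its itinerary is non-empty by Lemma \ref{sect}(i), and $\gamma$ translates its flow line forwards. The itinerary is thus a periodic path of $\gamma$. By Lemma \ref{fibre}, there are $m(\gamma)^2$ such fixed points.
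\end{proof}

\begin{remark}
If $x\in X_b$ and $\pi x$ is not a cusp, then every geodesic ending at $\pi x$ keeps returning to the thick part. By Lemma \ref{markov}, $x$ lies in $X_{b'}$ for exactly one edge $b\to b'$. Iterating gives a unique expansion of $x$, with M\"obius maps as digits. In this sense the boxes define a continued fraction algorithm.
\end{remark}

\subsection{Excursions into the cusps}\label{cusps}

It remains to verify condition (b) of Definition \ref{gs}. In this subsection, `almost all' means all but finitely many.

\begin{prop}\label{isgauss}
The boxes form a complete Gauss system.
\end{prop}
\begin{proof}
For a box $b$, let $K_b\subset\HH$ be the compact set of base points of its piece. Consider an edge $b\to b'$, realised by a flow segment of length $t$ between consecutive visits to $\Sigma$. The edges with $t\le5$ form finitely many orbits. If $t>5$, then by Lemma \ref{sect}(i) the part of the segment between times $2$ and $t-2$ lies in a single horoball $O_\zeta$, which is therefore within distance $2$ of both $K_b$ and $K_{b'}$. There are finitely many $\Gamma$-orbits of pairs consisting of a box and a horoball within distance $2$ of it. Hence the boxes within distance $2$ of a given $O_\zeta$ form finitely many $P_\zeta$-orbits. Every edge with $t>5$ is thus a translate of an edge $b\to ub'$ with $u\in P_\zeta$, where $(b,b',\zeta)$ belongs to a finite list.

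Fix such a triple, and suppose that $b\to ub'$ for infinitely many $u\in P_\zeta$. We must show that this holds for almost all $u$, and that $|g_{b'}^{-1}\zeta|>1$. As $u\to\infty$, the maps $u^{\pm1}$ converge to $\zeta$ pointwise on $S$, and uniformly on compact subsets of $S\setminus\{\zeta\}$. By Lemma \ref{nest}, $uX_{b'}\subset X_b$ and $u^{-1}Y_b\subset Y_{b'}$ for infinitely many $u$. Together with \eqref{ends}, this gives
\[\zeta\in\pi X_b\cap\pi Y_{b'},\qquad|g_{b'}^{-1}\zeta|\ge4\qquad\text{and}\qquad\zeta\notin\pi X_{b'}\cup\pi Y_b.\]
By \eqref{cuspnbhd}, we conclude the following.
\begin{itemize}
\item[$(*)$] A cell whose projection contains $\zeta$ contains $uX_{b'}$ and $u^{-1}Y_b$ for almost all $u$.
\end{itemize}
In particular, for almost all $u$ both $b$ and $ub'$ contain $Y_b\times uX_{b'}$. Moreover, $b$ comes strictly first. Otherwise Lemma \ref{nest} would give $X_b\subset uX_{b'}$, whereas $\zeta\in\pi X_b\setminus u\pi X_{b'}$.

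Suppose that for infinitely many $u$, a box $c_u$ lies between $b$ and $ub'$ in some itinerary. Apply Lemma \ref{excursion} with a compact set $K\supset K_b\cup K_{b'}$ such that $\Gamma K$ contains all base points of $\Sigma$. It shows that $K_{c_u}$ is within bounded distance of $K_b$ or of $uK_{b'}$. Hence there is a box $c$ such that either $c_u=c$ for infinitely many $u$, or $c_u=uc$ for infinitely many $u$.

In the first case, Lemma \ref{nest} gives $Y_b\subset Y_c$, and $uX_{b'}\subset X_c$ for infinitely many $u$. So $\zeta\in\pi X_c$, and by $(*)$ the box $c$ contains $Y_b\times uX_{b'}$ for almost all $u$. It comes after $b$, because it does so in one itinerary. It comes before $ub'$, because $\zeta\in\pi X_c\setminus u\pi X_{b'}$. Thus $b\to ub'$ fails for almost all $u$, a contradiction. In the second case we find in the same way that $\zeta\in\pi Y_c$, and that $c$ lies between $u^{-1}b$ and $b'$ for almost all $u$. This is again a contradiction, and (b) is proved.

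Finally, every loxodromic element has a positive power acting trivially on the finite fibres over its fixed points. Completeness now follows from Proposition \ref{coding}.
\end{proof}

\subsection{The determinant formula}\label{formula}

Let $\mathcal{P}$ be the set of ordered pairs $(A,B)\ne(\varnothing,\varnothing)$ of finite sets of walls for which $H_{A,B}:=\Gamma_A\cap\Gamma_B$ contains a loxodromic element.

\begin{lem}\label{pairs}
The set $\Gamma\backslash\mathcal{P}$ is finite. For $(A,B)\in\mathcal{P}$, the group $H_{A,B}$ acts cocompactly on the non-empty convex set $Q_{A,B}:=\bigcap_{C\in A\cup B}\hull(C)$, and $\delta(H_{A,B})\le\delta(\Gamma_C)$ for each $C\in A\cup B$.
\end{lem}
\begin{proof}
By Lemma \ref{axis}, $Q_{A,B}$ contains an axis. By (W1), any point of $Q_{A,B}$ can be moved into $K_0$ by an element of $\Gamma$. By (W2), only finitely many pairs $(A',B')$ have $Q_{A',B'}\cap K_0\ne\varnothing$. This gives the first claim. If $\gamma_1(A,B),\dots,\gamma_n(A,B)$ are the pairs of this kind in the orbit of $(A,B)$, then $Q_{A,B}\subset\bigcup_jH_{A,B}\gamma_j^{-1}K_0$, which gives the second. The last claim holds because a subgroup of finite index in $H_{A,B}$ preserves $C$.
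\end{proof}

We can now prove the main result.

\begin{thm}\label{main}
Let $\Gamma\subset\PSL_2(\C)$ be a lattice and $\W$ a wall system. There is a complete Gauss system for $\Gamma$ whose transfer operator satisfies, for $\re s>2$,
\begin{equation}\label{mainformula}
\det(1-\LL_s)=Z_\Gamma(s)\prod_{(A,B)\in\Gamma\backslash\mathcal{P}}Z_{H_{A,B}}(s,\chi_A\chi_B).
\end{equation}
The product is finite, the groups $H_{A,B}$ are convex cocompact, and $\LL_s$ continues meromorphically to $\C$ as in Proposition \ref{continuation}. For every $\Gamma$ and every $\varepsilon>0$, one can choose $\W$ so that all the $H_{A,B}$ have critical exponent at most $1+\varepsilon$.
\end{thm}
\begin{proof}
Take the system of Proposition \ref{isgauss}. By Proposition \ref{coding} and Lemma \ref{fibre}, its multiplicities are
\[M(\gamma)=m(\gamma)^2=\sum_{\gamma A=A,\ \gamma B=B}\chi_A(\gamma)\chi_B(\gamma),\]
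and the number of terms in this sum is bounded. Proposition \ref{det} therefore applies for $\re s>2$. Apply Lemma \ref{orbits} to the set of pairs of finite sets of walls. It gives
\[\sum_{[\gamma]_\Gamma}\nu_\Gamma(\gamma)M(\gamma)w_s(\gamma)=\sum_{(A,B)\bmod\Gamma}\ \sum_{[\gamma]_{H_{A,B}}}\nu_{H_{A,B}}(\gamma)\chi_A(\gamma)\chi_B(\gamma)w_s(\gamma).\]
The pair $(\varnothing,\varnothing)$ contributes $-\log Z_\Gamma(s)$, and the other pairs outside $\mathcal{P}$ contribute nothing. This proves \eqref{mainformula}. The remaining claims follow from Lemma \ref{pairs} and Corollary \ref{exist}.
\end{proof}

\subsection{Overcounting is unavoidable}\label{optimal}

By Proposition \ref{det}, the discrepancy between $\det(1-\LL_s)$ and $Z_\Gamma(s)$ is governed by the series $\sum\nu_\Gamma(\gamma)(M(\gamma)-1)w_s(\gamma)$. For the system of Theorem \ref{main}, this series converges absolutely for $\re s>1+\varepsilon$. We now show that its abscissa of absolute convergence is never less than $1$.

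In this subsection we consider an arbitrary Gauss system. A \emph{ray} is a path $(c_n)_{n\ge0}$. Its discs $D_{c_n}$ shrink to a point $\xi$, its \emph{limit}, and $p_{c_n}\to\xi$.

\begin{lem}\label{shadow}
There is a constant $R_0$, and for each compact $K\subset\HH$ a constant $R$, with the following property. Let $(c_n)$ be a ray with limit $\xi$, let $\eta\notin D_{c_0}$, and let $q_n$ be the point of the geodesic $(\eta,\xi)$ nearest to $p_{c_n}$. Then $q_n$ is within $R_0$ of $p_{c_n}$, and every point of $[q_0,\xi)\cap\Gamma K$ is within $R$ of some $p_{c_n}$.
\end{lem}
\begin{proof}
The first claim holds because $|g_{c_n}^{-1}\xi|\le\theta$ and $|g_{c_n}^{-1}\eta|\ge1$. Since $q_n\to\xi$, the segments $[q_n,q_{n+1}]$ cover $[q_0,\xi)$. Such a segment has bounded length unless $c_n\to c_{n+1}$ belongs to a translate of one of the finitely many cusp families. In that case we apply Lemma \ref{excursion}, after enlarging $K$.
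\end{proof}

\begin{lem}\label{compact}
Suppose that a sequence of rays starts at one vertex and that their limits converge to a point $\xi$ which is not a cusp. Then a subsequence converges, vertex by vertex, to a ray with limit $\xi$.
\end{lem}
\begin{proof}
Suppose that, along a subsequence, the rays agree up to a vertex $c$. If no next vertex occurs infinitely often, then along a further subsequence the next edges are distinct members $c\to ub'$ of a single cusp family. Its cusp $\zeta$ lies outside the closure of $D_{b'}$, so the discs $uD_{b'}$ converge to $\zeta$. This forces $\xi=\zeta$, which is excluded. A diagonal argument now gives a limiting ray, and $\xi$ lies in the closure of each of its discs.
\end{proof}

\begin{thm}\label{sharp}
Every complete Gauss system for a lattice $\Gamma\subset\PSL_2(\C)$ satisfies
\begin{equation}\label{diverge}
\sum_{[\gamma]_\Gamma,\ M(\gamma)\ge2}\nu_\Gamma(\gamma)(M(\gamma)-1)\,\ell(\gamma)e^{-\ell(\gamma)}=\infty.
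\end{equation}
In particular, no Gauss system has $M\equiv1$, even if finitely many closed geodesics and their iterates are disregarded.
\end{thm}
\begin{proof}
Let $S_2$ be the set of points that are limits of two rays without a common vertex. Let $S_1$ be the set of points that are neither cusps nor in $S_2$. We show that (i) $S_2$ is not a null set for one-dimensional Hausdorff measure, and (ii) it would be one if the sum in \eqref{diverge} were finite.

(i) The pairs $(\gamma^-,\gamma^+)$ are dense in $S\times S$, so the points $\gamma^+$ for which the axis of $\gamma$ passes within distance $1$ of $o$ are dense in $S$. By completeness and Lemma \ref{shadow}, each of them is the limit of a ray starting in a fixed finite set $F$ of vertices. By Lemma \ref{compact}, so is every point that is not a cusp.

Let $\Lambda_b$ be the set of points of $S_1$ that are limits of rays starting at $b$. By Lemma \ref{compact}, it is closed in $S_1$. It is also open in $S_1$. Indeed, suppose that points $\xi_k\in S_1\setminus\Lambda_b$ converge to $\xi\in\Lambda_b$, and choose rays from $F$ with limits $\xi_k$. A subsequence converges to a ray with limit $\xi$. As $\xi\notin S_2$, this ray shares a vertex $c$ with a ray from $b$. Then infinitely many of the chosen rays pass through $c$, and joining a path from $b$ to $c$ to their tails gives $\xi_k\in\Lambda_b$, a contradiction.

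Every point of $S_1$ lies in sets $\Lambda_b\subset D_b$ of arbitrarily small diameter, so $S_1$ is totally disconnected. Its complement therefore meets every vertical line in $\C$. Since there are countably many cusps, $S_2$ is not null.

(ii) Assume that the sum is finite. For a vertex $b$, let $J_b$ be the set of loxodromic $\gamma$ with $M(\gamma)\ge2$ for which there is a path from $b$ to $\gamma b$. Apply Lemma \ref{count} to the function which equals $\ell(\gamma)e^{-\ell(\gamma)}$ if $M(\gamma)\ge2$ and vanishes otherwise. Since $\ell(\gamma)/n\ge-\log\theta$ by \eqref{loops}, we obtain $\sum_{\gamma\in J_b}e^{-\ell(\gamma)}<\infty$.

For $\gamma\in J_b$, the M\"obius map $g_b^{-1}\gamma g_b$ has no pole in $\D$. The modulus of its derivative thus varies by a bounded factor on $\D_\theta$, and it equals $e^{-\ell(\gamma)}$ at the fixed point. Hence $\gamma g_b\D_\theta$ has diameter $O(e^{-\ell(\gamma)})$. The set $N_b$ of points lying in $\gamma g_b\D_\theta$ for infinitely many $\gamma\in J_b$ is therefore null. As there are countably many vertices, it suffices to show that $S_2\subset\bigcup_bN_b$.

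Let $(c_n)$ and $(c_n')$ be disjoint rays with limit $\xi$. After deleting initial segments, we may choose $\eta$ outside $D_{c_0}\cup D_{c_0'}$. Apply Lemma \ref{shadow} to both rays, with $K$ so large that $\Gamma K$ contains the $R_0$-neighbourhood of every base point. It shows that for large $n$, the point $p_{c_n}$ is within bounded distance of some $p_{c'_{n'}}$. Pairs of vertices at bounded distance form finitely many orbits. Hence there are strictly increasing indices $n_k,n_k'$ and elements $\gamma_k\in\Gamma$ such that
\[c_{n_k}=\gamma_kb\quad\text{and}\quad c'_{n_k'}=\gamma_kb',\qquad\text{where}\quad b:=c_{n_0},\quad b':=c'_{n_0'}.\]
For $k\ge1$, the segment of the first ray from $b$ to $\gamma_kb$ and the segment of the second from $b'$ to $\gamma_kb'$ extend to periodic paths of $\gamma_k$. Any path between $b$ and $b'$ has bounded length, since a path with $n$ edges contracts by $\theta^n$. So if the two periodic paths coincided for a large $k$, then $b'$ would lie on the first segment or $b$ on the second, contrary to disjointness. Thus $\gamma_k\in J_b$ for all large $k$. As $\xi\in\gamma_kg_b\D_\theta$ for all $k$, we get $\xi\in N_b$. This proves \eqref{diverge}.

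For the last statement, note that the proof only uses that the axes which carry a periodic path are dense among all geodesics. This remains true if finitely many closed geodesics are disregarded. Each of these contributes a finite amount to \eqref{diverge} unless its iterates have unbounded multiplicity. In the latter case, argue directly: if only finitely many closed geodesics were multiply coded, the elements of $J_b$ would have finitely many axes, because these axes pass within $R_0$ of $p_b$. Then each $N_b$ would be finite and $S_2$ countable, contradicting (i).
\end{proof}

\section{The spectrum of the Laplacian}\label{examples}

We close by showing, for two classes of lattices, that the extra factors in \eqref{mainformula} have no zeros or poles at the non-real points of the critical line. By Proposition \ref{continuation}, $\LL_s$ is holomorphic at these points, so $\det(1-\LL_s)$ vanishes there precisely when $\LL_s$ has the eigenvalue $1$.

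\subsection{Hyperbolic three-manifolds, revisited}

\begin{cor}\label{manifolds}
Let $\Gamma$ be a torsion-free lattice, let $\LL_s$ be as in Theorem \ref{main}, and let $t\ne0$ be real. The order of $\det(1-\LL_s)$ at $s=1+it$ equals the multiplicity of $1+t^2$ as an eigenvalue of the Laplacian on $L^2(\Gamma\backslash\HH)$. In particular, $1+t^2$ is such an eigenvalue if and only if $1$ is an eigenvalue of $\LL_{1+it}$.
\end{cor}
\begin{proof}
Each $H=H_{A,B}$ is torsion-free and convex cocompact. If $\chi$ is a non-trivial sign character of $H$, then Lemma \ref{orbits} with $\mathcal{T}=H/\ker\chi$ gives $Z_H(s,\chi)=Z_{\ker\chi}(s)/Z_H(s)$. By Theorem \ref{known}(ii), every factor of the product in \eqref{mainformula} is thus holomorphic and non-zero near $\{\re s\ge1\}\setminus\mathbb{R}$. For cyclic $H$, this is already clear from $\delta(H)=0$. Now apply Theorem \ref{known}(i).
\end{proof}

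\subsection{Bianchi groups, revisited}

Let $\mathcal{O}_d$ be the ring of integers of the imaginary quadratic field $\mathbb{Q}(\sqrt{-d})$, and let $\Gamma$ be commensurable with $\PSL_2(\mathcal{O}_d)$. Up to conjugacy, these are all the non-cocompact arithmetic lattices in $G$. They may have torsion, but here the walls can be taken to be round, and Theorem \ref{surfaces} is not needed.

Indeed, let $n$ be a positive integer which is not a norm from $\mathbb{Q}(\sqrt{-d})$. The matrices $\left(\begin{smallmatrix}\alpha&n\beta\\ \bar\beta&\bar\alpha\end{smallmatrix}\right)$ of determinant $1$ with $\alpha,\beta\in\mathcal{O}_d$ preserve the circle $|z|^2=n$. They form the group of norm one elements of an order in an indefinite quaternion division algebra over $\mathbb{Q}$, and hence a cocompact Fuchsian group (see \cite{MR}). The group $\mathrm{PGL}_2(\mathbb{Q}(\sqrt{-d}))$ commensurates $\Gamma$ and is dense in $G$. The images of our circle under this group are therefore limit sets of surface subgroups of $\Gamma$, and they separate points. As in Corollary \ref{exist}, finitely many orbits of them form a wall system $\W$.

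\begin{lem}\label{fuchsian}
Let $H=\Gamma_C$ for a round wall $C$, and let $\chi:H\to\{\pm1\}$ be a character. Then $Z_H(s,\chi)$ continues to a holomorphic function without zeros on $\{\re s>1/2\}\setminus\mathbb{R}$.
\end{lem}
\begin{proof}
The group $H$ acts faithfully and cocompactly on the plane $\hull(C)$, possibly reversing orientation, so $\delta(H)=1$. Its loxodromic elements act as translations or glide reflections, with $\kappa=e^{-\ell}$ and $\kappa=-e^{-\ell}$, respectively. The logarithmic derivative of $Z_H(s,\chi)$ differs by a function holomorphic in $\re s>0$ from
\[\Xi(s):=\sum_{[\gamma]_H}\nu_H(\gamma)\ell(\gamma)\chi(\gamma)\frac{e^{-s\ell(\gamma)}}{1-\kappa(\gamma)}.\]

Let $\Delta\ge0$ be the Laplacian on $\chi$-automorphic functions on the plane. We apply Selberg's trace formula to $(\Delta-s(1-s))^{-1}-(\Delta+2)^{-1}$ with $\re s>1$. The Abel transform of its kernel is $g_s-g_2$, where $g_s(u):=e^{-(s-1/2)|u|}/(2s-1)$. A point at distance $u$ from the axis of $\gamma$ is moved a distance whose hyperbolic cosine is $\cosh\ell+(\cosh\ell\mp1)\sinh^2u$, where $\kappa=\pm e^{-\ell}$. Integrating against $\cosh u\,du$ shows that the class of $\gamma$ contributes
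\[\nu_H(\gamma)\,\ell\,\chi(\gamma)\frac{(g_s-g_2)(\ell)}{\sqrt{2\cosh\ell\mp2}}=\nu_H(\gamma)\,\ell\,\chi(\gamma)\frac{(g_s-g_2)(\ell)}{e^{\ell/2}(1-\kappa)}.\]
These terms add up to $\Xi(s)/(2s-1)$ minus a constant. By the same computation, each of the finitely many classes of reflections contributes a constant multiple of $(g_s-g_2)(0)$. The identity and the finitely many classes of rotations contribute the usual terms, which are holomorphic in $\re s>1/2$. The trace itself is holomorphic on $\{\re s>1/2\}\setminus\mathbb{R}$, where $s(1-s)$ is not real. Hence $\Xi$ continues holomorphically to the two simply connected components of this set, and the lemma follows.
\end{proof}

\begin{cor}\label{bianchi}
Let $\Gamma$ be commensurable with a Bianchi group, and let $\LL_s$ be the transfer operator of Theorem \ref{main} for a round wall system $\W$. Then
\[\det(1-\LL_s)=Z_\Gamma(s)\,E(s)\prod_{C\in\Gamma\backslash\W}Z_{\Gamma_C}(s)\,Z_{\Gamma_C}(s,\chi_{\{C\}})^2,\]
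where $E$ is a finite product of zeta functions of virtually cyclic groups, holomorphic and non-zero in $\re s>0$. The conclusions of Corollary \ref{manifolds} hold for $\Gamma$.
\end{cor}
\begin{proof}
The pairs with $A\cup B=\{C\}$ are $(\{C\},\varnothing)$, $(\varnothing,\{C\})$ and $(\{C\},\{C\})$, and they give the displayed product. For every other pair in $\mathcal{P}$, the set $Q_{A,B}$ is an intersection of at least two planes and contains an axis, so it is a geodesic. Then $H_{A,B}$ is virtually cyclic and $\delta(H_{A,B})=0$. The last claim follows from Lemma \ref{fuchsian} and Theorem \ref{known}(i).
\end{proof}

In particular, for the Picard group and all other Bianchi groups the bound $1$ of Theorem \ref{sharp} is attained.

\begin{remark}
Three matters are left open. Our system is obtained by compactness, and we give no bound on its number of states. We have not identified the $1$-eigenfunctions of $\LL_{1+it}$ with Maass forms, as is done in \cite{LZ} for the Gauss map. Finally, although Theorem \ref{main} holds for all lattices, extending Corollary \ref{manifolds} to all lattices with torsion in the same way would require Theorem \ref{known}(ii) for orbifolds.
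\end{remark}

\end{document}
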